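\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{property}[theorem]{Property}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Ind}{\mathbb{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\MSE}{\mathrm{MSE}}
\newcommand{\Halmos}{\hfill$\square$}

\begin{document}
\title{Neighborhood Comparison and the Query Complexity of\\ Sparse Community Detection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how much of a sparse stochastic block model on $n$ vertices must be read in order to detect its communities, when an algorithm may adaptively ask for the neighbors of any vertex. Suppose every community has average degree $d$, and let $\lambda$ be the modulus of the second eigenvalue of the transition matrix between communities. We prove that the query complexity is $n^{\alpha+o(1)}$, where $\alpha=\ln d/(2\ln(d\lambda^2))$ if $d\lambda^4>1$ and $\alpha=1$ otherwise. Polynomially sublinear algorithms therefore have their own threshold, $d\lambda^4=1$, strictly above the Kesten--Stigum threshold $d\lambda^2=1$. The exponent is attained by comparing the boundaries of two breadth-first searches, as in iterative collaborative filtering. The lower bound is unconditional. It also shows that testing the edge expansion of a bounded-degree graph requires $n^{1-o(1)}$ queries, even if a small constant-factor loss in expansion is allowed.
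\end{abstract}

\section{Introduction}

Let $G$ be a random graph on $[n]$ in which each vertex $u$ has a hidden type $\theta_u$, and each pair $\{u,v\}$ is an edge with probability $\frac dn f(\theta_u,\theta_v)$. The average degree $d$ is a constant. The graph is available only through queries, each of which returns the neighbors of one vertex. We would like to decide whether the types affect the graph at all, and to estimate the affinity $f(\theta_u,\theta_v)$ of a given pair, with as few queries as possible.

A typical example is a social network that can only be crawled, where we ask whether two given users belong to the same community. Another is a recommendation service that must score one pair on demand without processing its whole database. The immediate neighborhoods of the two vertices are of no use here. If all communities have the same average degree, then fewer than about $\sqrt n$ queries reveal only a random forest, whose law does not depend on $f$. Information appears when different branches of the exploration meet.

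Borgs, Chayes, Shah and Yu \cite{BCSY}, building on Abbe and Sandon \cite{AS15}, exploit such meetings for sparse matrix estimation. They grow breadth-first trees around two vertices and compare the boundaries through edges that were not used in growing them. Their concern is how many entries must be observed, and their algorithm reads all observed entries. We apply their comparison to the number of queries, and show that no adaptive exploration has a better exponent.

\subsection{Summary of Contributions}

Let $\lambda$ be the largest modulus of a nontrivial eigenvalue of $f$, and define
\begin{equation}\label{e:alpha}
\alpha=\begin{cases}\dfrac{\ln d}{2\ln(d\lambda^2)}&\text{if } d\lambda^4>1,\\[2mm] 1&\text{if } d\lambda^4\le1.\end{cases}
\end{equation}
Our main result is that detection and estimation both have query complexity $n^{\alpha+o(1)}$. This holds for any fixed number of communities, with any proportions and any affinities that give equal average degrees and $0<\lambda<1$. For two symmetric communities with edge probabilities $a/n$ and $b/n$, the exponent is below $1$ exactly when
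\[(a-b)^4>2(a+b)^3,\]
whereas an algorithm that reads the whole graph needs only $(a-b)^2>2(a+b)$. When this model has $\alpha<1$, the transition is from nothing to everything: $n^{\alpha-\varepsilon}$ queries do no better than guessing, and $O(n^\alpha\ln n)$ queries come arbitrarily close to the Bayes estimator based on the whole graph.

The main work is the lower bound. An adaptive algorithm chooses where to explore using the same randomness that appears in the likelihood ratio, which defeats the usual second moment calculation. We prove an inequality that bounds the likelihood ratio by a positive sum over the explored graph. Adaptivity costs a polylogarithmic factor for each edge outside the exploration forest, and only a factor arbitrarily close to $1$ for each edge inside it. This distinction yields the exact exponent.

\subsection{Related Work}

We discuss in turn algorithms that read the whole graph, sublinear algorithms, and query lower bounds.

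The Kesten--Stigum threshold \cite{KS66} was predicted to govern efficient community detection in \cite{DKMZ}. For two symmetric communities, detection is impossible below it \cite{MNS15} and recovery better than chance is possible above it \cite{Mas14,MNS18}. The positive result was extended to general models in \cite{BLM,AS18}, and the optimal accuracy for two communities was determined in \cite{MNS16,YP}. All of these algorithms process the entire graph. A fourth-power eigenvalue condition already appears among the sufficient conditions in the analysis of sphere comparison in \cite{AS15}. Our lower bound shows that such a condition is necessary for any method that reads a polynomially small part of the graph.

Sublinear algorithms based on collisions of random walks are known for testing expansion \cite{GR00,KS11,NS10}, testing cluster structure \cite{CPS,CKKMP}, answering cluster membership queries \cite{GKLMS}, and testing bipartiteness and related constraint systems \cite{PY,FR}. The testers for expansion distinguish conductance $\phi$ from being far from conductance of order $\mu\phi^2$, using $n^{1/2+\mu}$ queries. The clustering algorithms require the outer conductance of the clusters to be a small multiple of the squared inner conductance. These guarantees are designed for worst-case graphs and do not locate a threshold in the block model.

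Goldreich and Ron \cite{GR02} proved an $\Omega(\sqrt n)$ lower bound for testing expansion. The closest earlier work to our lower bound is that of Chiplunkar, Kapralov, Khanna, Mousavifar and Peres \cite{CKKMP}; see also Yoshida \cite{Yos11}. For a signed analogue of the block model on a random regular graph with noise rate $\varepsilon$, they prove a bound of $n^{1/2+\Omega(\varepsilon)}$, and deduce a bound of the same form for expansion. They leave the constant in the exponent undetermined. They also point out that all known expansion testers need a separation between the accepted and rejected conductances. We find the exact exponent for the block model, and show that no tester with $n^{1-\Omega(1)}$ queries can dispense with a separation. Linear lower bounds are known for other problems, such as $3$-colorability \cite{BOT}. As far as we know, neither the exponent \eqref{e:alpha} nor a near-linear lower bound for expansion was known.

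Several tools are borrowed. Expanding a likelihood ratio over cycles is standard in this area \cite{MNS15}. A logarithmic loss per level also appears in Fourier bounds for decision trees \cite{Tal,SSW}. Our martingale estimate combines Burkholder's good-$\lambda$ method \cite{Bur} with a supermartingale of Bercu and Touati \cite{BT}.

\section{Setup}

\subsection{Model and Assumptions}

\paragraph{Block Model.} The types $\theta_1,\dots,\theta_n\in[k]$ are independent with law $\pi$, and $\pi_{\min}=\min_a\pi_a>0$. The function $f:[k]^2\to[0,\infty)$ is symmetric, and $d>1$. Given the types, each pair $\{u,v\}$ is an edge independently with probability $\frac dnf(\theta_u,\theta_v)$. We write $\bP_f$ for this model and $\bP_0$ for the Erd\H os--R\'enyi model $G(n,d/n)$. The parameters $k,\pi,f,d$ are fixed as $n\to\infty$, and implicit constants may depend on them.

\paragraph{Equal Degrees and Spectrum.} We assume $\sum_bf(a,b)\pi_b=1$ for all $a$. The Markov operator $(Tg)(a)=\sum_bf(a,b)\pi_bg(b)$ is self-adjoint on $L^2(\pi)$. Let $1,q_1,\dots,q_{k-1}$ be an orthonormal eigenbasis, with eigenvalues $1,\lambda_1,\dots,\lambda_{k-1}$. Define
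\begin{align*}
\Delta(a,b)&=f(a,b)-1=\textstyle\sum_j\lambda_jq_j(a)q_j(b),\\
\Delta_0(a,b)&=\Ind(a=b)/\pi_a-1=\textstyle\sum_jq_j(a)q_j(b).
\end{align*}
We assume that $\lambda=\max_j|\lambda_j|$ lies in $(0,1)$. Writing $\lambda=d^{-\beta}$, definition \eqref{e:alpha} becomes
\begin{equation}\label{e:beta}
1/\alpha=1+\max(0,1-4\beta).
\end{equation}

\paragraph{Queries.} A query names a vertex and returns its set of neighbors. Algorithms may be adaptive and randomized, and they know $n,d,\pi,f$. The \emph{view} of an algorithm consists of its coins and the answers it receives.

\subsection{Discussion on the Query Model}

If the communities have different average degrees, the degree distribution is a nontrivial Poisson mixture, and constantly many queries detect it. Equal degrees are thus the only case of interest for detection. Our oracle is at least as strong as one that returns a single neighbor or a degree, so the lower bound covers that oracle too. We place no limit on computation in the lower bound.

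\subsection{Goal}

A \emph{test} must decide between $\bP_f$ and $\bP_0$. An \emph{estimator} is given a pair of vertices, which by symmetry we call $1$ and $2$, and outputs a number $\hat F$. Its error is
\[\MSE(\hat F)=\E_f\big[(\hat F-f(\theta_1,\theta_2))^2\big].\]
The constant estimate $\hat F=1$ has error $\sigma_f^2=\sum_j\lambda_j^2$. The aim is to improve on it by a constant. We say that an event holds with high probability if its probability tends to $1$. The notation $\tilde O$ hides powers of $\ln n$.

\section{Algorithm}

Assume $d\lambda^4>1$, so that $\frac12<\alpha<1$. Let $t$ be the smallest even integer with $d^t\ge n^\alpha\sqrt{\ln n}$. For distinct vertices $u,v$ we compute a statistic as follows.

\medskip\noindent
(1) Run breadth-first search from $u$ to depth $t$ in the graph with $v$ removed. Let $\cS_{u,s}$ be its $s$-th level.\\
(2) Run breadth-first search from $v$ to depth $t$ in the graph with $\cS_{u,0},\dots,\cS_{u,t}$ removed. Let $\cS_{v,s}$ be its $s$-th level.\\
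(3) Count the edges $e(\cS_{u,t},\cS_{v,t})$ between the two last levels, and output
\begin{equation}\label{e:Z}
Z(u,v)=\frac1{(d\lambda)^{2t}}\Big(\frac nd\,e(\cS_{u,t},\cS_{v,t})-|\cS_{u,t}|\,|\cS_{v,t}|\Big).
\end{equation}
If these steps would need more than $n^\alpha\ln n$ queries, we stop and output $0$. The test reports communities if $|Z(u,v)|$ exceeds a small constant for one of constantly many pairs. The estimator truncates and rescales $Z(1,2)$.

\subsection{Computational Complexity}

The expected number of paths of length $s$ from a vertex is at most $d^s$, under both models. Each search therefore visits $O(d^t)=o(n^\alpha\ln n)$ vertices in expectation, and the query limit is reached with probability $o(1)$. All degrees are $O(\ln n)$ with high probability, so the running time is $\tilde O(n^\alpha)$.

\subsection{Discussion}

The statistic \eqref{e:Z} is a centered, unweighted version of the bilinear form in neighborhood boundaries used in \cite{BCSY}. We need no sample splitting, because the searches do not depend on the pairs counted in step (3).

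The following heuristic explains the exponent. The two boundaries span about $d^{2t}/n$ edges, with fluctuations of order $d^t/\sqrt n$. Each boundary has a bias of order $\lambda^t$, which shifts the count by about $(d\lambda)^{2t}/n$. The shift is visible once $(d\lambda^2)^t\gg\sqrt n$, that is, once $d^t\gg n^\alpha$. This is polynomially smaller than $n$ exactly when $d\lambda^4>1$.

\section{Results}

\subsection{More than $n^\alpha$ queries}

\begin{theorem}\label{t:upper}
Suppose $d\lambda^4>1$. For every $\delta>0$ there is a test that makes $O_\delta(n^\alpha\ln n)$ queries and, for large $n$, errs with probability at most $\delta$ under both $\bP_f$ and $\bP_0$. There is also an estimator that makes at most $n^\alpha\ln n$ queries and satisfies $\limsup_n\MSE(\hat F)<\sigma_f^2$.
\end{theorem}

In the \emph{symmetric two-community model}, the types are uniform on $\{\pm1\}$ and $f(a,b)=1+\lambda_1ab$. Here the same number of queries gives the best possible accuracy.

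\begin{theorem}\label{t:opt}
Consider the symmetric two-community model with $d\lambda^4>1$, and let $F^*=\E_f[f(\theta_1,\theta_2)\mid G]$. For every $\delta>0$ there is an estimator that makes $O_\delta(n^\alpha\ln n)$ queries and satisfies $\MSE(\hat F)\le\MSE(F^*)+\delta$ for large $n$.
\end{theorem}

\subsection{Fewer than $n^\alpha$ queries}

\begin{theorem}\label{t:lower}
Fix $\varepsilon>0$, and let $\alpha$ be given by either case of \eqref{e:alpha}. For any algorithm that makes at most $n^{\alpha-\varepsilon}$ queries, the laws of its view under $\bP_f$ and $\bP_0$ are at total variation distance $o(1)$. Any estimator that makes at most $n^{\alpha-\varepsilon}$ queries satisfies $\MSE(\hat F)\ge\sigma_f^2-o(1)$.
\end{theorem}

\subsection{Discussion}

When $d\lambda^4\le1<d\lambda^2$, the communities can be partly recovered in polynomial time, yet $n^{1-\varepsilon}$ queries reveal nothing about them. For example, this is the case for two communities with edge probabilities $24/n$ and $8/n$, where $d\lambda^2=4$. At the other extreme, if a small fraction $\eta$ of the edges cross between two symmetric communities, then $\alpha=\frac12+\frac{2\eta}{\ln d}+O(\eta^2)$.

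Our results determine the exponent only. In particular, we do not prove that $\Omega(n)$ queries are necessary when $d\lambda^4<1$.

\section{Proof Sketch for Analyzing Adaptive Queries}

We replace the graph by a game in which the only information is whether a vertex has been seen before. This section gives the reduction and states the key lemma about the game.

The \emph{collision game} has $m=o(n)$ steps. At step $i$ the player creates node $i$, either as a root or as a child of an earlier node. The referee then answers either that $i$ is \emph{new}, or that it \emph{collides with} a specified earlier node $v$ that was new. There are two versions.
\begin{itemize}
\item In the \emph{null game}, $i$ collides with each earlier new node with probability $1/n$.
\item In the \emph{planted game}, $i$ first receives a hidden type $\theta_i$. This equals $b$ with probability $\pi_b$ if $i$ is a root, and with probability $f(\theta_u,b)\pi_b$ if $i$ is a child of $u$. Then $i$ collides with each earlier new node $v$ with probability $(1+\Delta_0(\theta_i,\theta_v))/n$.
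\end{itemize}
In both versions, $i$ is new with the remaining probability. In this game $\theta_i$ denotes the type of a node rather than a vertex. The degree $d$ enters only through a restriction on the player.

\begin{property}[Regular Growth]\label{p:growth}
A strategy is regular if, in every play, each node has at most $d^r\ln^2n$ descendants exactly $r$ generations below it, for all $r\ge0$.
\end{property}

\begin{lemma}\label{l:sim}
Consider an algorithm that makes at most $Q$ queries, where $1\le Q\le n^{1-\Omega(1)}$. There is a randomized strategy with $m=\lceil Q\ln n\rceil$ steps that produces a simulated view with the following properties.
\begin{enumerate}
\item Up to total variation $o(1)$, the simulated view has the law of the true view under $\bP_0$ in the null game, and under $\bP_f$ in the planted game. The latter holds jointly with the types of the vertices seen.
\item Nodes $1$ and $2$ are roots, and they represent vertices $1$ and $2$.
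\item The strategy satisfies Property \ref{p:growth} with $\frac12d^r\ln^2n$ in place of $d^r\ln^2n$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:key}
If $m\le n^{\alpha-\varepsilon}$ for a fixed $\varepsilon>0$, then the answers in the planted and null games are at total variation distance $o(1)$, uniformly over deterministic regular strategies.
\end{lemma}

Lemma \ref{l:key} is proved in Section \ref{s:key}, in three steps. We write the likelihood ratio as a polynomial whose monomials are graphs without leaves. We then bound it by a positive sum in which each forest edge has weight about $\lambda^2$. Finally we control that sum through the operator norm of the weighted ancestor matrix of the forest. This norm involves the series $\sum_r\lambda^{2r}d^{r/2}$, which is the source of the threshold $d\lambda^4=1$.

\paragraph{Proof of Lemma \ref{l:sim}.}
We treat $\bP_f$; the model $\bP_0$ is the case of a single type. First replace each edge probability $df/n$ by $1-e^{-df/n}$. This costs $O(n^{-3})$ in relative entropy per pair, hence $o(1)$ in total variation. Now $G$ is the support of a multigraph with independent Poisson multiplicities. By invariance under relabeling, we may attach the names seen by the algorithm to the vertices by a uniform bijection, revealed as needed. Condition on the types, and let $\hat\pi$ be their empirical law. With high probability $\|\hat\pi-\pi\|_\infty\le n^{-1/2}\ln n$.

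We generate the view by drawing vertices, creating one node per draw. Begin with two uniform vertices, drawn as roots and named $1$ and $2$. They coincide with probability $1/n$, in which case we halt. Then proceed as follows.
\begin{itemize}
\item If the algorithm queries a name that has not been used, draw uniform vertices as roots until an unseen one appears, and give it that name.
\item When vertex $x$ is queried for the first time, draw a Poisson number of vertices, with mean $d\sum_bf(\theta_x,b)\hat\pi_b$. The draws are independent, and each equals $v$ with probability proportional to $f(\theta_x,\theta_v)$. They become children of the first node of $x$. Give each unseen vertex a uniform unused name. Return the drawn vertices, omitting $x$ and all previously queried vertices, together with the previously queried vertices already known to be adjacent to $x$.
\end{itemize}
By Poisson splitting, this gives the correct law. The view is determined by the numbers of children, by which draws repeat earlier ones, and by independent coins.

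Each draw can be made by choosing a type $b$ and then a uniform vertex of that type. It repeats each previously seen vertex of type $b$ with probability $1/(n\hat\pi_b)$. Now replace $\hat\pi$ by $\pi$ in the laws of the numbers of children, the types, and the repetitions. During the first $m$ draws, each of these $O(m)$ conditional laws changes by $O(n^{-1}\ln^2n)$ in relative entropy. By the chain rule and Pinsker's inequality, the total variation changes by $o(1)$. The resulting process is the planted game. Its numbers of children are independent Poisson$(d)$ variables, so the player can generate them.

The player halts the simulation if it would exceed $m$ nodes or violate item 3, and fills any remaining steps with roots. The expected number of nodes needed is $O(Q)$, so the first event has probability $o(1)$. When a node is created, its future descendants are contained in a Poisson$(d)$ Galton--Watson tree independent of the past. By Lemma \ref{l:gw} and a union bound over at most $m$ nodes and $m$ generations, the second event also has probability $o(1)$. \Halmos

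\section{Extensions}

\subsection{Testing Expansion}

The edge expansion of a graph is the minimum of $e(S,S^c)/|S|$ over $0<|S|\le n/2$. A graph of maximum degree $D$ is $\eta$-far from a property if more than $\eta Dn$ edges must be changed to obtain it.

\begin{corollary}\label{c:exp}
There are constants $D$, $\eta>0$ and $h>h'>0$ with the following property. Any algorithm that, on graphs of maximum degree $D$, distinguishes with probability $2/3$ between edge expansion at least $h$ and being $\eta$-far from edge expansion at least $h'$ must make $n^{1-o(1)}$ queries.
\end{corollary}

\paragraph{Proof of Corollary \ref{c:exp}.}
Take the symmetric two-community model with a large integer $d$ and $\lambda_1=d^{-1/4}$, so that $\alpha=1$. Fix a $2d$-regular graph $X$ on $[n]$ whose second adjacency eigenvalue is at most $3\sqrt{2d}$. Such graphs exist for all large $n$ \cite{Fri}. Let $G'$ be the union of $X$ and those edges of $G$ whose ends both have degree at most $2d$ in $G$. Its maximum degree is at most $D=4d$, and one query to $G'$ can be answered with $2d+1$ queries to $G$.

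Under $\bP_0$ and for large $d$, Markov's inequality shows that with probability at least $0.99$ at most $n$ edges of $G$ are discarded or already lie in $X$. For every $S$ we have
\[e_X(S,S^c)\ge(2d-3\sqrt{2d})\,|S|\,(1-|S|/n).\]
This is at least $\frac32d|S|$ when $|S|\le n/10$. By Chernoff's bound and a union bound, with high probability $e_G(S,S^c)\ge d|S|(1-|S|/n)-n\sqrt d$ for all $S$. Adding these bounds for $n/10<|S|\le n/2$, we find that $G'$ has edge expansion at least $h=\frac32d-C\sqrt d$ with probability at least $0.98$, where $C$ is absolute.

Under $\bP_f$, let $S$ be the smaller community. With high probability $|S|=n/2-o(n)$ and
\[e_{G'}(S,S^c)/|S|\le d+\tfrac12d(1-\lambda)+o(1)=\tfrac32d-\tfrac12d^{3/4}+o(1).\]
Changing $n$ edges raises this ratio by at most $2+o(1)$. So for large $d$, the graph $G'$ is $\frac1{4d}$-far from edge expansion $h'=\frac32d-\frac13d^{3/4}$, and $h'<h$. The algorithm therefore distinguishes $\bP_f$ from $\bP_0$ with constant advantage, and Theorem \ref{t:lower} applies. \Halmos

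\medskip
The ratio $h/h'$ is a fixed constant slightly above $1$. We do not know whether the full quadratic loss of the testers in \cite{KS11,NS10} is necessary.

\section{Proofs for Theorems \ref{t:upper}, \ref{t:opt}, and \ref{t:lower}}

\subsection{Analyzing the Algorithm: Proofs of Theorems \ref{t:upper} and \ref{t:opt}}

Consider a Poisson$(d)$ Galton--Watson tree whose root has type $\theta\sim\pi$, and in which a child of a node of type $a$ has type $b$ with probability $f(a,b)\pi_b$. Let $\mathcal J=\{j:|\lambda_j|=\lambda\}$. For $j\in\mathcal J$, the quantities
\[(d\lambda_j)^{-s}\sum_{x\text{ at depth }s}q_j(\theta_x)\]
form a martingale in $s$ whose increments have variance $O((d\lambda^2)^{-s})$. Since $d\lambda^2>1$, it converges in $L^2$ to a limit $\xi_j$ with $\E[\xi_j\mid\theta]=q_j(\theta)$. This is the martingale of \cite{KS66}. Let $(\theta_u,\xi(u))$, $u=1,2,\dots$, be independent copies of $(\theta,(\xi_j)_{j\in\mathcal J})$, and set
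\[Z_\infty(u,v)=\sum_{j\in\mathcal J}\lambda_j\,\xi_j(u)\,\xi_j(v).\]
The following lemma is proved in Section \ref{s:limit}.

\begin{lemma}\label{l:limit}
Suppose $d\lambda^4>1$ and fix $N$. Under $\bP_f$, the types $(\theta_u)_{u\le N}$ and the statistics $(Z(u,v))_{u<v\le N}$ converge jointly in distribution to $(\theta_u)_{u\le N}$ and $(Z_\infty(u,v))_{u<v\le N}$. Under $\bP_0$, each $Z(u,v)$ tends to $0$ in probability.
\end{lemma}

\paragraph{Proof of Theorem \ref{t:upper}.}
By orthonormality, $\E[Z_\infty(1,2)\Delta(\theta_1,\theta_2)]=\sum_{j\in\mathcal J}\lambda_j^2\ge\lambda^2$. Hence $p_0=\bP(|Z_\infty(1,2)|>c)$ is positive for some $c>0$. Report communities if $|Z(2i-1,2i)|>c$ for some $i\le N$. By Lemma \ref{l:limit}, the error probability is $o(1)$ under $\bP_0$ and at most $(1-p_0)^N+o(1)$ under $\bP_f$. Take $N$ large.

For estimation, let $[z]_C$ denote $z$ truncated to $[-C,C]$. Choose $C$ so that $\E[[Z_\infty(1,2)]_C\,\Delta(\theta_1,\theta_2)]\ge\lambda^2/2$. The estimate $\hat F=1+\eta[Z(1,2)]_C$ satisfies
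\[\limsup_n\MSE(\hat F)\le\sigma_f^2-\eta\lambda^2+\eta^2C^2,\]
which is less than $\sigma_f^2$ for small $\eta>0$. \Halmos

\paragraph{Proof of Theorem \ref{t:opt}.}
It is equivalent to estimate $\theta_1\theta_2$. We follow the scheme of \cite{MNS16}, in which noisy information on the boundary of a small ball is propagated to its center. On the tree above, let $X_r$ be the posterior mean of the root type given the tree and the types at depth $r$. Let $\tilde X_r$ be the posterior mean when each of these types is instead observed through an independent copy of a fixed symmetric channel of positive capacity. Yu and Polyanskiy \cite{YP} prove that $X_r$ and $\tilde X_r$ have the same limit in distribution as $r\to\infty$. We use the channel from $\theta$ to $\xi=\xi_1$. It is symmetric, and it has positive capacity because $\E[\xi\mid\theta]=\theta$. Fix $r$ with $(\E\tilde X_r^2)^2\ge(\E X_r^2)^2-\delta$.

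The depth-$r$ balls around vertices $1$ and $2$ converge in law to two independent trees. Suppose the types of all vertices at distance at least $r$ from both are revealed. The posterior of the remaining types is then the product of the two tree posteriors, multiplied by factors from the non-edges. These factors are constant up to $1+o_P(1)$, since the revealed types sum to $o_P(n)$. So no function of $G$ estimates $\theta_1\theta_2$ with mean squared error below $1-(\E X_r^2)^2-o(1)$.

Our estimator explores the two balls and deletes the vertices at depth less than $r$. It picks $N$ further vertices, and computes $Z(x,y)$ in the remaining graph for all pairs among these and the vertices at depth $r$. Condition on two explored trees of bounded size and on their types. The unseen types are independent with law $\pi_b(1+O(1/n))$. So the remaining graph is within $o(1)$ in total variation of a block model on $n-O(1)$ vertices, conditioned on the types at depth $r$. By Lemma \ref{l:limit}, the statistics converge to $\lambda_1\xi(x)\xi(y)$, where the $\xi(x)$ are independent outputs of the channel.

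For large $N$, with probability at least $1-\delta$ three of the further vertices have $\xi\ne0$. In that case the pairwise products determine all the $\xi(x)$ up to a common sign. They therefore determine the product of the two copies of $\tilde X_r$, which estimates $\theta_1\theta_2$ with error $1-(\E\tilde X_r^2)^2$. We thus have a function of the two trees and the limiting statistics, bounded by $1$, with error at most $1-(\E X_r^2)^2+O(\delta)$. Approximate it in $L^2$ by a bounded continuous function that vanishes on all but finitely many pairs of trees, and apply this function to the computed statistics. Only constantly many statistics are needed. Rescaling $\delta$ finishes the proof. \Halmos

\subsection{Analyzing Arbitrary Algorithms: Proof of Theorem \ref{t:lower}}

The claim about views follows from Lemma \ref{l:sim} and from Lemma \ref{l:key}, applied with $\varepsilon/2$ to each value of the player's coins.

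For estimation, we may assume $0\le\hat F\le\max f$. Let $\mathcal A$ be the strategy from Lemma \ref{l:sim}. Let $\mathcal A'$ be the same strategy, except that node $2$ is made a child of node $1$. By item 3 of that lemma, both are regular. In the null game they give $\hat F$ the same law. In the planted game, the joint law of types and answers under $\mathcal A'$ has density $f(\theta_1,\theta_2)$ with respect to that under $\mathcal A$. Applying Lemma \ref{l:key} to both strategies gives
\[\E_f[\hat F f(\theta_1,\theta_2)]=\E_f[\hat F]+o(1).\]
Since $\E\Delta(\theta_1,\theta_2)=0$, we conclude that
\[\MSE(\hat F)=\sigma_f^2+\E_f[(\hat F-1)^2]-2\E_f[\hat F\Delta(\theta_1,\theta_2)]\ge\sigma_f^2-o(1).\]
This proves Theorem \ref{t:lower}. \Halmos

\section{Proving the statistic converges when $d\lambda^4>1$}\label{s:limit}

This section proves Lemma \ref{l:limit}. We may ignore the query limit, which is reached with probability $o(1)$. Put $\mu=d^t/n=n^{-\Omega(1)}$.

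\subsection{Growth of the two searches}

Work under $\bP_f$. For either search, let $y_s(b)$ be the number of vertices of type $b$ in level $s$, divided by $\pi_b$. Then $\langle y_s,q_j\rangle$ is the sum of $q_j(\theta_x)$ over that level, where the inner product is that of $L^2(\pi)$. Write $y^\perp$ for the projection of $y$ orthogonal to the constants. Let $s_0$ be the smallest even integer above $\sqrt{\ln n}$.

\begin{lemma}\label{l:search}
With high probability, both searches satisfy $\|y_s^\perp\|=\tilde O((d\lambda)^s)$ for all $s\le t$, and
\[\frac{y_t^\perp}{(d\lambda)^t}=(T/\lambda)^{t-s_0}\frac{y_{s_0}^\perp}{(d\lambda)^{s_0}}+o(1).\]
\end{lemma}

\paragraph{Proof of Lemma \ref{l:search}.}
By Markov's inequality and a union bound, with high probability $\|y_s\|=\tilde O(d^s)$ for all $s\le t$. Also, with high probability the empirical law of the types satisfies $\|\hat\pi-\pi\|_\infty\le n^{-1/2}\ln n$.

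Let $\pi_bz_s(b)$ be the number of vertices of type $b$ that are unavailable when level $s+1$ is formed. Thus $z_s$ is a sum of distinct level vectors of the two searches, and $\|z_s\|=\tilde O(d^t)$. Given the types and the earlier levels, $\pi_by_{s+1}(b)$ is binomial with $n\hat\pi_b-\pi_bz_s(b)$ trials and success probability
\[1-\prod_{x\text{ in level }s}\Big(1-\frac dnf(\theta_x,b)\Big)=1-e^{-d(Ty_s)(b)/n}+\tilde O(d^s/n^2).\]
Define $\varphi(x,z)=(n-z)(1-e^{-x/n})-x$. By Bernstein's inequality, with high probability, for all $s<t$ and all $b$,
\[y_{s+1}(b)=d(Ty_s)(b)+\varphi\big(d(Ty_s)(b),z_s(b)\big)+\tilde O(d^{s/2}).\]
The last term includes the error $\tilde O(d^s/\sqrt n)$ due to $\hat\pi$.

In the relevant range, $|\partial_x\varphi|\le(x+z)/n=\tilde O(\mu)$ and $|\partial_z\varphi|\le x/n=\tilde O(d^s/n)$. The norm $\|y^\perp\|$ is comparable to $\max_{b,b'}|y(b)-y(b')|$, so
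\[y_{s+1}^\perp=dTy_s^\perp+\tilde O\Big(d^{s/2}+\mu\|y_s^\perp\|+\frac{d^s}n\|z_s^\perp\|\Big).\]
Let $A$ be the maximum of $\|y_s^\perp\|/(d\lambda)^s$ over $s\le t$ and both searches. Since $d\lambda>1$, we have $\|z_s^\perp\|=O(A(d\lambda)^t)$. Moreover $\frac{d^s}n(d\lambda)^t\le\mu(d\lambda)^s$. Therefore
\[\frac{y_{s+1}^\perp}{(d\lambda)^{s+1}}=(T/\lambda)\frac{y_s^\perp}{(d\lambda)^s}+\tilde O\big((d\lambda^2)^{-s/2}+\mu A\big).\]
The operator $T/\lambda$ is a contraction on the complement of the constants. Iterating from $s=0$ gives $A\le\tilde O(1)+\tilde O(\mu)A$, so $A=\tilde O(1)$. Iterating from $s=s_0$ gives the second claim, with error $\tilde O((d\lambda^2)^{-s_0/2}+\mu)=o(1)$. \Halmos

\subsection{Proof of Lemma \ref{l:limit}}

Given the types and the levels of both searches, the pairs in $\cS_{u,t}\times\cS_{v,t}$ are independent edges with their original probabilities. Let $y_t$ and $y_t'$ be the last level vectors of the two searches. The conditional mean of $Z(u,v)$ is
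\begin{equation}\label{e:mean}
(d\lambda)^{-2t}\sum_j\lambda_j\langle y_t,q_j\rangle\langle y_t',q_j\rangle
\end{equation}
under $\bP_f$, and $0$ under $\bP_0$. In both cases the conditional variance is
\[O\big(n|\cS_{u,t}||\cS_{v,t}|(d\lambda)^{-4t}\big)=O_P\big(n(d\lambda^2)^{-2t}\big)=o_P(1),\]
because $(d\lambda^2)^t=(d^t)^{1/(2\alpha)}\gg\sqrt n$. This proves the claim for $\bP_0$.

Under $\bP_f$, the depth-$s_0$ neighborhoods of the vertices $1,\dots,N$ have at most $n^{0.1}$ vertices in total, with high probability. Apply Lemma \ref{l:sim} to their exploration. No collision occurs, with high probability, so they can be coupled with $N$ independent copies of the tree. For $j\in\mathcal J$ and even $s$ we have $\lambda_j^s=\lambda^s$. Lemma \ref{l:search} thus gives $\langle y_t,q_j\rangle/(d\lambda)^t=\xi_j(u)+o_P(1)$, and likewise for $v$. For $j\notin\mathcal J$ the same quantity is $o_P(1)$, because $|\lambda_j/\lambda|^{t-s_0}=n^{-\Omega(1)}$. Substituting in \eqref{e:mean} proves the lemma. \Halmos

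\section{Proving collisions are uninformative when $m\le n^{\alpha-\varepsilon}$}\label{s:key}

This section proves Lemma \ref{l:key}. Fix a deterministic regular strategy. Unless stated otherwise, probabilities refer to the null game. Let $\cF_i$ be generated by the first $i$ answers, so that the parent of node $i$ is $\cF_{i-1}$-measurable.

By \eqref{e:beta}, we can fix $\zeta\in(\max(0,1-4\beta),1)$ and $\delta>0$ such that $m^{1+\zeta}\le n^{1-2\delta}$. As $\zeta>1-4\beta$, we have $\lambda^2d^{(1-\zeta)/2}<1$. So we can fix $\gamma>1$ such that $\rho=\gamma^3\lambda^2$ satisfies
\begin{equation}\label{e:rho}
\rho\,d^{(1-\zeta)/2}<1.
\end{equation}
Throughout, $n$ is large in terms of these constants.

\subsection{Expansion of the Likelihood Ratio}

Let $B_i$ be the set of new nodes before $i$. For each $v<i$ we introduce a \emph{solid} edge and a \emph{dashed} edge $e=(i,v)$, with variables
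\[
x_e=\begin{cases}\Ind(v\text{ is the parent of }i)&\text{if $e$ is solid},\\[1mm]
\Ind(i\text{ collides with }v)-\dfrac{\Ind(v\in B_i,\ i\text{ is new})}{n-|B_i|}&\text{if $e$ is dashed}.\end{cases}
\]
The solid edges $(i,\cdot)$ form \emph{slot} $2i-1$, and the dashed edges $(i,\cdot)$ form slot $2i$. A \emph{pattern} is a set of edges with at most one in each slot. A graph is \emph{leafless} if no vertex has degree exactly $1$.

Given the types, the ratio of the planted and null probabilities of the $i$-th answer is $1+\sum_ex_e\Delta_0(\theta_i,\theta_v)$, summed over $e=(i,v)$ in slot $2i$. The conditional law of $\theta_i$ has density $1+\sum_ex_e\Delta(\theta_i,\theta_v)$ with respect to $\pi$, summed over slot $2i-1$. Multiplying these and averaging, the likelihood ratio is
\[L=\sum_\Phi c_\Phi x^\Phi,\qquad c_\Phi=\E\prod_{(i,v)\in\Phi\text{ solid}}\Delta(\theta_i,\theta_v)\prod_{(i,v)\in\Phi\text{ dashed}}\Delta_0(\theta_i,\theta_v).\]
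Here $\Phi$ ranges over patterns, $x^\Phi=\prod_{e\in\Phi}x_e$, and the types in $c_\Phi$ are independent with law $\pi$.

\begin{lemma}\label{l:coef}
If $\Phi$ has $s$ solid and $j$ dashed edges, then $c_\Phi^2\le b_\Phi:=\Ind(\Phi\text{ is leafless})\,\lambda^{2s}\pi_{\min}^{-10j}$.
\end{lemma}

\paragraph{Proof of Lemma \ref{l:coef}.}
Averaging over the type of a leaf gives $0$, so suppose $\Phi$ is leafless. Its solid edges form a forest whose leaves are ends of dashed edges. This forest has at most $2j$ vertices of degree at least $3$. Cutting it at these vertices and at the ends of dashed edges splits it into at most $4j$ paths. Averaging over the interior of a path of length $\ell$ gives the kernel $\sum_i\lambda_i^\ell q_i(a)q_i(b)$, which is at most $\lambda^\ell/\pi_{\min}$ in absolute value by Cauchy--Schwarz. Since $|\Delta_0|\le1/\pi_{\min}$, we get $|c_\Phi|\le\lambda^s\pi_{\min}^{-5j}$. \Halmos

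\subsection{Concentration of an Adaptive Polynomial}

For a dashed edge $e=(i,v)$, let $\omega_e=\Ind(i\text{ collides with }v)+1/n$. Suppose $D=\sum_ex_eg_e$, where $e$ ranges over slot $2i$ and each $g_e$ is $\cF_{i-1}$-measurable. Then
\begin{equation}\label{e:var}
\E[D\mid\cF_{i-1}]=0,\qquad D^2+\E[D^2\mid\cF_{i-1}]\le3\sum_e\omega_eg_e^2.
\end{equation}
Indeed, $D=g_{(i,v)}$ if $i$ collides with $v$, and $D^2\le\frac m{(n-m)^2}\sum_eg_e^2\le\frac1n\sum_eg_e^2$ if $i$ is new.

Put $\kappa=\ln^5n$. Let $y_e=\gamma x_e$ for solid edges and $y_e=\kappa\omega_e$ for dashed edges, and define
\[\Gamma=\sum_\Phi b_\Phi\,y^\Phi.\]

\begin{lemma}\label{l:chaos}
With high probability, $(L-1)^2\le\Gamma-1$.
\end{lemma}

\paragraph{Proof of Lemma \ref{l:chaos}.}
For $0\le\ell\le2m$ and a pattern $\Phi$ that uses only slots above $\ell$, define
\[L_\ell(\Phi)=\sum_\Psi c_{\Phi\cup\Psi}\,x^\Psi,\qquad\Gamma_\ell(\Phi)=\sum_\Psi b_{\Phi\cup\Psi}\,y^\Psi,\qquad R_\ell(\Phi)=\frac{L_\ell(\Phi)^2}{\Gamma_\ell(\Phi)},\]
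where $\Psi$ ranges over patterns in the slots up to $\ell$. If the denominator vanishes then so does the numerator, and we set $0/0=0$. We have
\begin{equation}\label{e:rec}
L_\ell(\Phi)=L_{\ell-1}(\Phi)+\sum_{e\in\text{slot }\ell}x_eL_{\ell-1}(\Phi+e),
\end{equation}
and the same recursion holds for $\Gamma_\ell$ with $y_e$ in place of $x_e$.

Call a vertex $i$ of $\Phi$ \emph{pending} if $2i-1\le\ell$. Let $h=h_\ell(\Phi)$ be the sum of the degrees in $\Phi$ of the pending vertices. With $p=\ln^2n$, we prove by induction on $\ell$ that
\begin{equation}\label{e:ind}
\|R_\ell(\Phi)\|_p\le2\cdot3^{h_\ell(\Phi)}.
\end{equation}

Let $\tau$ be the largest pending vertex and put $\ell'=2\tau-1$. If there is none, put $\ell'=0$. A solid slot $2i-1$ in $(\ell',\ell]$ contributes nothing to either recursion. This is because $i$ is not a vertex of $\Phi$ and no earlier slot touches $i$, so $i$ would be a leaf. Hence
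\[L_\ell(\Phi)=L_{\ell'}(\Phi)+M,\qquad\Gamma_\ell(\Phi)=\Gamma_{\ell'}(\Phi)+G,\]
where
\[M=\sum_ex_eL_{2i-1}(\Phi+e),\qquad G=\sum_ey_e\Gamma_{2i-1}(\Phi+e),\]
and both sums are over the dashed edges $e=(i,v)$ with $\ell'<2i\le\ell$.

\medskip\noindent\emph{The martingale term.} The coefficients $L_{2i-1}(\Phi+e)$ are $\cF_{i-1}$-measurable, so the partial sums of $M$ form a martingale. The partial sums of $G$ are adapted and nondecreasing. Let $X$ be the maximum of $R_{2i-1}(\Phi+e)$ over the at most $m^2$ edges in these sums. Since $h_{2i-1}(\Phi+e)\le h+2$, the induction hypothesis gives $\|X\|_p\le m^{2/p}\cdot2\cdot3^{h+2}$.

By \eqref{e:var}, the hypothesis of Lemma \ref{l:mart} holds with $3X/\kappa$ in place of $X$. The sum $G$ consists of at most $(m+1)^{2m}$ monomials, and each nonzero one lies between $n^{-O(m)}$ and $n^{O(m)}$. So we may take $N=n^2$ in that lemma. As $n^{1/p}\to1$, we obtain
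\begin{equation}\label{e:MG}
\|M^2/G\|_p\le O(p^2/\kappa)\,3^h=o(1)\,3^h,
\end{equation}
uniformly in $\ell$ and $\Phi$.

\medskip\noindent\emph{The induction step.} We use the inequality $(\sum_ia_i)^2/\sum_ib_i\le\sum_ia_i^2/b_i$. If $\ell'=0$, Lemma \ref{l:coef} gives $R_\ell(\Phi)\le1+M^2/G$, and \eqref{e:ind} follows. This includes the base case $\ell=0$. Otherwise apply \eqref{e:rec} once more, at the solid slot $\ell'$. At most one variable in that slot is nonzero, so
\[R_\ell(\Phi)\le R_{\ell'-1}(\Phi)+\gamma^{-1}\max_{e\in\text{slot }\ell'}R_{\ell'-1}(\Phi+e)+M^2/G.\]
Let $g\ge1$ be the degree of $\tau$ in $\Phi$. Then $h_{\ell'-1}(\Phi)=h-g$ and $h_{\ell'-1}(\Phi+e)=h-g+1$.

If $g=1$, the first term vanishes, because $\tau$ remains a leaf. The $L^p$ norm of the right side is then at most
\[\gamma^{-1}m^{1/p}\cdot2\cdot3^h+o(1)\,3^h\le2\cdot3^h.\]
If $g\ge2$, it is at most $2\cdot3^{h-2}+2\cdot3^{h-1}+o(1)\,3^h\le2\cdot3^h$. This proves \eqref{e:ind}.

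Finally take $\Phi=\emptyset$ and $\ell=2m$. Then $M=L-1$, $G=\Gamma-1$ and $h=0$. The lemma follows from \eqref{e:MG} and Markov's inequality. \Halmos

\subsection{Regular Spread of Collisions}

It remains to show that $\Gamma\to1$ in probability. Let $H$ be the multigraph on $[m]$ whose edges are the forest edges and the collisions. Let $E$ be the set of ends of collisions. Put
\[M_r=\min(m,d^r\ln^2n),\qquad R=\lfloor\sqrt{\ln n}\rfloor,\qquad j_0=\lceil2/\delta\rceil.\]

\begin{lemma}\label{l:spread}
With high probability the following hold.
\begin{enumerate}
\item[(a)] For every node $u$ and every $r$, at most $4(mM_r/n+\ln^2n)$ nodes of $E$ lie exactly $r$ generations below $u$.
\item[(b)] Every connected subgraph of $H$ with at most $R$ edges is acyclic and contains at most $j_0$ collisions.
\end{enumerate}
\end{lemma}

\paragraph{Proof of Lemma \ref{l:spread}.}
For (a), fix $u$ and $r\le m$. Whether node $i$ lies $r$ generations below $u$ is $\cF_{i-1}$-measurable, and at most $M_r$ nodes do so. Let $Y$ be the number of collisions with an end among these nodes. It is a sum of indicators whose conditional probabilities add up to at most $mM_r/n$. Thus $\E2^Y\le e^{mM_r/n}$, and $Y\le2(mM_r/n+\ln^2n)$ except with probability $e^{-\ln^2n}$. Each collision has two ends, and a union bound over $u$ and $r$ gives (a).

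For (b), consider a connected subgraph with at most $R$ edges, of which $j\ge1$ are collisions. Deleting the collisions leaves at most $j+1$ subtrees of the forest, and at most $j$ if the subgraph has a cycle. We describe the collisions as follows. First list the top node of each subtree. Then, for each end of each collision, give its subtree and its rank, in order of creation, among the nodes at most $R$ generations below the top of that subtree. By regular growth, each end has at most $(R+1)^2d^R\ln^2n=n^{o(1)}$ descriptions.

Fix such a description. Whether node $i$ fits a described end is $\cF_{i-1}$-measurable. The later ends of the $j$ collisions are distinct nodes. When each is created, it collides with its designated partner with conditional probability at most $1/n$. So the description is realized with probability at most $n^{-j}$. Since $m\le n^{1-2\delta}$, the probability of a cycle is at most
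\[\sum_{j\ge1}(j+1)\big(m\,n^{-1+o(1)}\big)^j\le\sum_{j\ge1}n^{-\delta j}=o(1).\]
Likewise, the probability of more than $j_0$ collisions is at most $m\sum_{j>j_0}n^{-\delta j}=o(1)$. \Halmos

\medskip
Form $H^+$ by adding to $H$ one \emph{background} edge for each pair of nodes. These edges account for the term $1/n$ in $\omega_e$.

\begin{lemma}\label{l:density}
Suppose (b) holds. A leafless subgraph of $H^+$ with $s$ forest edges, $j$ collisions and $g$ background edges satisfies $j\le6j_0s/R+2j_0g$.
\end{lemma}

\paragraph{Proof of Lemma \ref{l:density}.}
Delete the background edges, and consider a component with $\ell\ge1$ edges. It is covered by a walk of length $2\ell$, which we cut into at most $2\ell/R+1$ walks of length at most $R$. So it contains at most $j_0(2\ell/R+1)$ collisions. If it has a cycle, then $\ell>R$ and this is at most $3j_0\ell/R$. Otherwise it has at least two leaves, each an end of a background edge, so there are at most $g$ such components. Summing gives $j\le3j_0(s+j)/R+j_0g$. The claim follows since $3j_0/R\le\frac12$. \Halmos

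\subsection{Weight of Paths and Cycles}

Give each forest edge weight $\rho$, each collision weight $w_c=\ln^{-3}n$, and each background edge weight $w_b=n^{\delta-1}$. The weight of a subgraph of $H^+$ is the product of the weights of its edges. Two parallel edges count as a cycle.

\begin{lemma}\label{l:paths}
With high probability, the total weight $\Pi$ of all directed paths in $H^+$ is $\tilde O(n^{1-2\delta})$, and the total weight of all cycles in $H^+$ is $o(1)$.
\end{lemma}

\paragraph{Proof of Lemma \ref{l:paths}.}
Assume the conclusions of Lemma \ref{l:spread}. Let $U_r(u,v)=1$ if $v$ lies exactly $r$ generations below $u$, and $0$ otherwise. Put $U=\sum_r\rho^rU_r$. The rows of $U_r$ have disjoint supports, so its operator norm satisfies
\[\|U_r\|^2\le M_r\le m^\zeta d^{r(1-\zeta)}\ln^2n.\]
By \eqref{e:rho}, $\|U\|=O(m^{\zeta/2}\ln n)$. Let $U_E$ consist of the columns of $U$ indexed by $E$. The same argument with (a) gives
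\[\|U_E\|=O\big(\sqrt{m^{1+\zeta}/n}\,\ln n+\ln n\big)=O(\ln n).\]

Let $A$ be the adjacency matrix of the collisions. It is supported on $E\times E$, and $\|A\|\le j_0$ because (b) bounds its degrees. With $B=w_cA+w_b\mathbf1\mathbf1^\top$, we have
\[\|UBU^\top\|\le w_cj_0\|U_E\|^2+w_bm\|U\|^2=O(1/\ln n)+\tilde O(n^{-\delta})\le\tfrac12.\]
The forest path between $u$ and $v$, if there is one, has weight at most $(U^\top U)(u,v)$. This is seen by taking the term of their lowest common ancestor. A path in $H^+$ alternates between possibly empty forest paths and other edges. Therefore
\[\Pi\le\sum_{j\ge0}\mathbf1^\top U^\top(UBU^\top)^jU\mathbf1\le2m\|U\|^2=\tilde O(n^{1-2\delta}).\]
Cycles that contain a background edge have total weight at most $w_b\Pi=o(1)$.

For the other cycles we return to the unconditioned game. Let $Y_i$ be the total weight of the cycles of $H$ whose largest node is $i$. Each consists of a collision $(i,v)$ and a path from $i$ to $v$ that starts with the parent edge of $i$ and uses no node above $i$. Such paths are $\cF_{i-1}$-measurable, and each is closed by a collision with conditional probability at most $1/n$. Hence $\sum_i\E[Y_i\mid\cF_{i-1}]\le\Pi/n$, which is at most $n^{-\delta}$ with high probability.

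Stop $\sum_iY_i$ just before the running sum of these conditional expectations exceeds $n^{-\delta}$. The stopped sum has mean at most $n^{-\delta}$, and it equals the full sum with high probability. Markov's inequality completes the proof. \Halmos

\subsection{Proof of Lemma \ref{l:key}}

Fix a play in which the conclusions of Lemmas \ref{l:spread} and \ref{l:paths} hold. Split each $\omega_e$ into its two terms, and note that $\kappa\pi_{\min}^{-10}\le\ln^6n$. Then
\[\Gamma\le\sum_\Phi(\gamma\lambda^2)^s(\ln^6n)^j\Big(\frac{\ln^6n}n\Big)^g,\]
where $\Phi$ now ranges over the leafless subgraphs of $H^+$, and $s,j,g$ are as in Lemma \ref{l:density}.

We compare this sum with an auxiliary percolation on $H^+$, in which each edge is open independently with probability equal to its weight divided by $\gamma$. For the rest of the proof, $\bP$ and $\E$ refer to this percolation. Put $\eta=\ln^{-5}n$. The ratio of the summand above to $\eta^{j+g}\bP(\Phi\text{ is open})$ equals
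\[\gamma^{-s}\,(\gamma\ln^{14}n)^j\,(\gamma n^{-\delta}\ln^{11}n)^g.\]
This is at most $1$ by Lemma \ref{l:density}, since $(\gamma\ln^{14}n)^{6j_0/R}\to1$ and $n^{-\delta}$ beats every power of $\ln n$.

Next we count the leafless subgraphs with a given set of $j+g$ non-forest edges. Their forest edges lie in the union of the forest paths between the ends of those edges. As in Lemma \ref{l:coef}, this union splits into at most $4(j+g)$ paths, and each path must be used entirely or not at all. So there are at most $16^{j+g}$ such subgraphs. Let $\mathcal C$ be the union of all open leafless subgraphs, which is itself leafless, and let $|\mathcal C|$ be its number of edges. We have shown that
\begin{equation}\label{e:core}
\Gamma\le\E(1+16\eta)^{|\mathcal C|}.
\end{equation}

Put $K=\lceil\ln^2n\rceil$. Call a subgraph a \emph{piece} if it is a cycle with at most $K$ edges or a path with exactly $K$ edges. Take a maximal family of edge-disjoint pieces in $\mathcal C$, and let $\nu$ be its size. The remaining edges of $\mathcal C$ form a forest with no path of length $K$. Since $\mathcal C$ is leafless, every leaf of this forest lies on a member of the family. The forest therefore has at most $(K+1)\nu$ leaves and at most $K(K+1)\nu$ edges. Thus $|\mathcal C|\le K(K+2)\nu$, and $(1+16\eta)^{|\mathcal C|}\le2^\nu$.

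Now $2^\nu$ is at most the number of families of edge-disjoint open pieces. Edge-disjoint pieces are open independently, so \eqref{e:core} and Lemma \ref{l:paths} give
\[\Gamma\le\exp\Big(\sum_{\text{pieces }P}\bP(P\text{ is open})\Big)\le\exp\big(o(1)+\gamma^{-K}\Pi\big)=1+o(1).\]
By Lemma \ref{l:chaos}, $L\to1$ in probability in the null game. The total variation distance is the null expectation of $\max(1-L,0)$, so it tends to $0$. All the estimates are uniform over regular strategies. \Halmos

\begin{thebibliography}{99}
\small
\bibitem{AS15} E. Abbe and C. Sandon. Community detection in general stochastic block models: fundamental limits and efficient algorithms for recovery. In \emph{FOCS}, 2015.
\bibitem{AS18} E. Abbe and C. Sandon. Proof of the achievability conjectures for the general stochastic block model. \emph{Comm. Pure Appl. Math.}, 2018.
\bibitem{BT} B. Bercu and A. Touati. Exponential inequalities for self-normalized martingales with applications. \emph{Ann. Appl. Probab.}, 2008.
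\bibitem{BOT} A. Bogdanov, K. Obata, and L. Trevisan. A lower bound for testing 3-colorability in bounded-degree graphs. In \emph{FOCS}, 2002.
\bibitem{BLM} C. Bordenave, M. Lelarge, and L. Massouli\'e. Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. \emph{Ann. Probab.}, 2018.
\bibitem{BCSY} C. Borgs, J. T. Chayes, D. Shah, and C. L. Yu. Iterative collaborative filtering for sparse matrix estimation. arXiv:1712.00710.
\bibitem{Bur} D. L. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.}, 1973.
\bibitem{CKKMP} A. Chiplunkar, M. Kapralov, S. Khanna, A. Mousavifar, and Y. Peres. Testing graph clusterability: algorithms and lower bounds. In \emph{FOCS}, 2018. arXiv:1808.04807.
\bibitem{CPS} A. Czumaj, P. Peng, and C. Sohler. Testing cluster structure of graphs. In \emph{STOC}, 2015.
\bibitem{DKMZ} A. Decelle, F. Krzakala, C. Moore, and L. Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Phys. Rev. E}, 2011.
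\bibitem{FR} Y. Fei and R. Rubinfeld. Testing bipartiteness in logarithmic rounds. arXiv:2606.13583, 2026.
\bibitem{Fri} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.}, 2008.
\bibitem{GKLMS} G. Gluch, M. Kapralov, S. Lattanzi, A. Mousavifar, and C. Sohler. Spectral clustering oracles in sublinear time. In \emph{SODA}, 2021.
\bibitem{GR00} O. Goldreich and D. Ron. On testing expansion in bounded-degree graphs. ECCC TR00-020, 2000.
\bibitem{GR02} O. Goldreich and D. Ron. Property testing in bounded degree graphs. \emph{Algorithmica}, 2002.
\bibitem{KS11} S. Kale and C. Seshadhri. An expansion tester for bounded degree graphs. \emph{SIAM J. Comput.}, 2011.
\bibitem{KS66} H. Kesten and B. P. Stigum. Additional limit theorems for indecomposable multidimensional Galton--Watson processes. \emph{Ann. Math. Statist.}, 1966.
\bibitem{Mas14} L. Massouli\'e. Community detection thresholds and the weak Ramanujan property. In \emph{STOC}, 2014.
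\bibitem{MNS15} E. Mossel, J. Neeman, and A. Sly. Reconstruction and estimation in the planted partition model. \emph{Probab. Theory Related Fields}, 2015.
\bibitem{MNS16} E. Mossel, J. Neeman, and A. Sly. Belief propagation, robust reconstruction and optimal recovery of block models. \emph{Ann. Appl. Probab.}, 2016.
\bibitem{MNS18} E. Mossel, J. Neeman, and A. Sly. A proof of the block model threshold conjecture. \emph{Combinatorica}, 2018.
\bibitem{NS10} A. Nachmias and A. Shapira. Testing the expansion of a graph. \emph{Inform. and Comput.}, 2010.
\bibitem{PY} P. Peng and Y. Yoshida. Sublinear-time algorithms for Max Cut, Max E2Lin$(q)$, and Unique Label Cover on expanders. In \emph{SODA}, 2023. arXiv:2210.12601.
\bibitem{SSW} A. A. Sherstov, A. A. Storozhenko, and P. Wu. An optimal separation of randomized and quantum query complexity. In \emph{STOC}, 2021.
\bibitem{Tal} A. Tal. Towards optimal separations between quantum and randomized query complexities. In \emph{FOCS}, 2020.
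\bibitem{Yos11} Y. Yoshida. Lower bounds on query complexity for testing bounded-degree CSPs. In \emph{CCC}, 2011.
\bibitem{YP} Q. Yu and Y. Polyanskiy. Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations. \emph{IEEE Trans. Inform. Theory}, 2024.
\end{thebibliography}

\appendix
\section{Proof of Extra Lemmas}

\begin{lemma}\label{l:gw}
Let $Y_r$ be the size of generation $r$ of a Poisson$(d)$ Galton--Watson tree with $d>1$, and let $c=e^{-1/(d-1)}$. Then $\bP(Y_r>xd^r)\le e^{1-cx}$ for all $r\ge0$ and $x>0$.
\end{lemma}

\paragraph{Proof of Lemma \ref{l:gw}.}
For $0\le a\le1$ and $r\ge1$, the inequality $e^z-1\le z+z^2$ on $[0,1]$ gives
\[\E\big[e^{aY_r/d^r}\mid Y_{r-1}\big]=\exp\big(dY_{r-1}(e^{a/d^r}-1)\big)\le\exp\big(a(1+d^{-r})Y_{r-1}/d^{r-1}\big).\]
Since $c\prod_{r\ge1}(1+d^{-r})\le1$, we can iterate from $a=c$ to obtain $\E e^{cY_r/d^r}\le e$. Now apply Markov's inequality. \Halmos

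\begin{lemma}\label{l:mart}
On a finite probability space, let $M_i=D_1+\dots+D_i$ be a martingale with $M_0=0$, and put
\[V_i=\sum_{s\le i}\big(D_s^2+\E[D_s^2\mid\cF_{s-1}]\big).\]
Let $G_i$ be adapted and nondecreasing, with $G_0=0$ and $G_m\in\{0\}\cup[2^{-N},2^N]$ for a positive integer $N$. Suppose a random variable $X\ge0$ satisfies $V_i\le XG_i$ for all $i\le m$. Then for every $p\ge1$,
\[\|M_m^2/G_m\|_p\le128\,p^2\,(16N+8)^{1/p}\,\|X\|_p.\]
\end{lemma}

\paragraph{Proof of Lemma \ref{l:mart}.}
For all real $z$ we have $e^{z-z^2/2}\le1+z+z^2/2$. It follows, as in \cite{BT}, that $\exp(aM_i-a^2V_i/2)$ is a supermartingale for every real $a$. Hence, given the past at any stopping time, the probability that $M$ later moves by at least $u$ while $V$ has increased by at most $v$ is at most $2e^{-u^2/(2v)}$.

Fix $g>0$, and let $M^*=\max\{|M_i|:G_i\le g\}$. For $x>0$, let $\tau$ be the first $i$ with $G_i\le g$ and $|M_i|>x$. This is a stopping time, and it is finite exactly when $M^*>x$. Suppose that $M^*>(1+1/p)x$ and $\sqrt{gX}\le x/(8p)$. Then $|D_\tau|\le x/(8p)$, so $|M_\tau|\le x+x/(8p)$. After $\tau$, the martingale must therefore move by at least $7x/(8p)$ while $V$ increases by at most $(x/(8p))^2$. Thus
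\[\bP\big(M^*>(1+1/p)x\big)\le2e^{-24}\,\bP(M^*>x)+\bP\big(8p\sqrt{gX}>x\big).\]
Integrate against $2p\,x^{2p-1}dx$. Since $(1+1/p)^{-2p}-2e^{-24}\ge e^{-2}-2e^{-24}\ge\frac18$, we get
\[\E(M^*)^{2p}\le8(8p)^{2p}g^p\,\E X^p.\]
If $g/2<G_m\le g$, then $M_m^2/G_m\le2(M^*)^2/g$. If $G_m=0$, then $M_m=0$. Summing over the $2N+1$ values $g=2^{-N},\dots,2^N$ proves the lemma. \Halmos

\end{document}
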